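# Intersection of terrains and penetration depth of convex polyhedra in almost linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** A *terrain* of size $n$ is a bivariate function whose graph consists of $n$ semialgebraic patches of constant complexity. The overlay of two terrains can have quadratic size. We show that their minimum vertical distance can nevertheless be computed in $O(n^{1+\varepsilon})$ deterministic time, for any $\varepsilon>0$.

In particular, two polyhedral terrains can be tested for intersection within this time. This improves the exponent $4/3$ of Chazelle, Edelsbrunner, Guibas and Sharir (1994).

We obtain the same running time for the penetration depth of two convex polyhedra in $\mathbb R^3$, the width of a point set in $\mathbb R^3$, the thinnest annulus containing a planar point set, and the longest segment in a simple polygon in general position. To our knowledge, the best previous bound for each of these four problems was $O(n^{3/2+\varepsilon})$ expected time, due to Agarwal and Sharir (1996) and Agarwal et al. (2000).

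## 1 Introduction

The problem of deciding whether two convex polyhedra in $\mathbb R^3$ intersect is well understood. Dobkin and Kirkpatrick [16] solved it in linear time, and Chazelle [8] constructed the intersection within the same bound. Barba and Langerman [5] showed that logarithmic time suffices once each polyhedron has been preprocessed on its own. Collision detection raises two further questions: how deeply do the objects overlap, and what can be done when they are not convex? Throughout, $n$ denotes the total size of the input and $\varepsilon>0$ is an arbitrarily small constant.

The *penetration depth* of two convex polyhedra is the length of a shortest translation that makes their interiors disjoint. If the direction of the translation is prescribed, Dobkin et al. [15] compute its length in $O(\log^2 n)$ time after preprocessing. Minimizing over all directions has proved much harder. The penetration depth of a polyhedron with itself is its *width*, which Houle and Toussaint [19] computed in $O(n^2)$ time in 1988. Chazelle et al. [10] lowered this to $O(n^{8/5+\varepsilon})$. Randomized algorithms with expected times $O(n^{17/11+\varepsilon})$ and $O(n^{3/2+\varepsilon})$ were then given by Agarwal, Aronov and Sharir [1] and by Agarwal and Sharir [3]. Agarwal et al. [2] extended the last bound to the penetration depth of two different polyhedra.

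Two planar problems went through the same three exponents [4, 1, 3]. One is to find the thinnest annulus containing a point set, a standard measure of roundness. The other is to find the longest segment in a simple polygon, which Chazelle and Sharir [13] first solved in subquadratic time.

For arbitrary nonconvex polyhedra, collision detection is at least as hard as Hopcroft's point–line incidence problem [17]. A basic intermediate class is that of polyhedral terrains. Chazelle et al. [11] showed how to test whether one such terrain lies above another in $O(n^{4/3+\varepsilon})$ time.

All these problems have the same form. Two functions are given, each on a planar subdivision of linear size, and we seek the minimum of their difference. The subquadratic algorithms for width and for terrains group the crossings of the two subdivisions into complete bipartite families. They then solve each family as a problem on points and surfaces in a parameter space. In this paper, we use at every level of the recursion the fact that the pieces of each subdivision are disjoint, and can therefore be ordered.

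In Section 2 we reduce the problem to ordered instances, and in Section 3 we give a pruning step for them. In Section 4 we amplify this step and minimize the difference of two semialgebraic terrains in $O(n^{1+\varepsilon})$ time. Section 5 derives the same bound for all the problems above. The algorithms are deterministic and exact. They run on a real RAM, with the usual convention that an operation on semialgebraic sets of constant complexity takes constant time.

### 1.1 Outline

Think of the patches of one terrain as the rows of a matrix, and of the patches of the other as its columns. We keep the best value found so far, and call an entry *critical* if it would improve this value.

A sample of the rows lets us enclose the columns in a constant number of solids, each met by few rows. This is the standard use of sampling [14, 18]. Our solids extend downwards to infinity, so any two are comparable over each point of the plane.

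Divide the rows into $K$ consecutive groups. Along a single column, the upper envelope of the solids is a one-dimensional object. Using this, we find a few solids that together hide any other solid in all but $O(\log K)$ groups. Because the columns are ordered, the same few solids serve a whole run of consecutive columns, and there are only a constant number of runs. A critical entry therefore lies in one of the few groups chosen by its column, or in one of the few rows suspected by its run.

The number of runs is too large for this step to give a good recurrence directly. We therefore apply it at every level of a deep tree on the rows and let the levels vote. Each vote roughly halves the portion of the columns that an average row must still consider. In the end, the critical entries are covered by two families of subproblems. One divides the rows with little duplication of columns, and the other divides the columns with little duplication of rows.

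## 2 Terrains and ordered instances

We call a semialgebraic set *tame* if its ambient dimension and the number and degrees of its defining polynomials are bounded by a constant. This constant may depend on the corresponding bound for the input patches. It never depends on $\varepsilon$ or on the parameters chosen below. The constants in running times may depend on all of these.

We use four known facts.

**F1** (quantifier elimination; see [6]). A set defined from tame sets by a fixed first-order formula is tame. A semialgebraic set has a number of connected components bounded in terms of its description complexity, and these components can be computed.

**F2** (cylindrical decomposition [6], or [9]). Given $t\ge2$ tame sets in $\mathbb R^d$, we can partition $\mathbb R^d$ into $t^{O(1)}$ tame cells, each contained in or disjoint from each given set. The complexity of a cell does not depend on $t$.

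**F3** (nets [18, 20]). Fix a bound on the complexity of tame sets and a constant $0<\eta<1/2$. From $n$ tame sets in $\mathbb R^3$ we can select $O(\eta^{-2})$, deterministically and in $O(n)$ time, so that any tame set missing all the selected sets meets at most $\eta n$ of the given ones.

**F4** (Davenport–Schinzel sequences [21]). Fix $s$. A sequence on $t\geq 2$ symbols with no two equal adjacent terms and no alternating subsequence $i,j,i,j,\dots$ of length $s$ has length $O(t\log t)$.

A *terrain* of size $n$ is a partial function on $\mathbb R^2$ whose graph is given as a disjoint union of $n$ tame sets, called *patches*. It need not be continuous. The *base* of a patch is its projection to the plane. Thus the bases of a terrain are pairwise disjoint.

Let $f$ and $g$ be terrains. For a patch $a$ of $f$ and a patch $b$ of $g$, define their *contact set* by
$$T(a,b)=\{t\in\mathbb R:\ f(u)-g(u)\le t\text{ for some $u$ in the bases of both $a$ and $b$}\}.$$
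This set is empty, all of $\mathbb R$, or of the form $(\lambda,\infty)$ or $[\lambda,\infty)$. Contact sets are therefore totally ordered by inclusion, and our task is to find a pair with the largest one. From this pair we obtain in constant time the infimum of $f-g$ on the common domain, and a point attaining it if there is one.

The algorithm maintains the largest contact set $U$ seen so far, together with a pair that defines it. Initially $U=\emptyset$. To *examine* a pair is to compute its contact set and update $U$. A pair $(a,b)$ is *critical* if $T(a,b)\not\subseteq U$. Since $U$ only grows, a pair that is not critical never becomes critical. We are done when no critical pair remains.

### Ordered instances

Let $J\subseteq\mathbb R$ be an interval, possibly unbounded or a single point. A *band* over $J$ is a tame subset of $J\times\mathbb R$ whose section at each $x\in J$ is an interval. We require it to contain a specified tame graph of a continuous function on $J$, called its *spine*. The cells of a planar cylindrical decomposition are bands, so every base splits into $O(1)$ bands.

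The spines of two disjoint bands over $J$ never meet. Hence one of the bands has smaller $y$-coordinates than the other at every $x\in J$. This orders any family of disjoint bands over $J$.

An *ordered instance* consists of some patches of $f$, called *rows*, and some patches of $g$, called *columns*, with the following properties.

**O1.** The bases of the columns are disjoint bands over a common interval $I$.

**O2.** The bases of the rows are disjoint bands over subintervals of $I$. Any two of these subintervals are equal or disjoint.

The columns are listed in the order of their bands. The rows are listed from left to right by interval, and in the order of their bands within each interval. Deleting rows or columns leaves an ordered instance.

The following reduction is a variant of the hereditary segment tree of [11].

**Lemma 2.1.** *The problem for two terrains of total size $n$ reduces, in $O(n\log^3 n)$ time, to ordered instances of total size $O(n\log^2 n)$.*

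*Proof.* Split every base into bands. The endpoints of their intervals partition the $x$-axis into $O(n)$ points and open intervals. Build a balanced binary tree on these, so that each node represents an interval. Cut each patch into $O(\log n)$ pieces, each having as its base a band over the interval of a node.

The bases of two pieces can meet only if the node of one is a descendant of the node of the other, where a node counts as its own descendant. For each node $v$ and each depth $t$, form an instance as follows. Its columns are the pieces of $g$ at $v$, and its rows are the pieces of $f$ at the descendants of $v$ of depth $t$. Properties O1 and O2 hold.

Do the same with $(f,g)$ replaced by $(-g,-f)$. This exchanges the roles of the terrains and preserves their difference. Every pair of pieces with intersecting bases now occurs in some instance, and every piece occurs in $O(\log n)$ instances. Sorting the instances gives the time bound. ∎

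We use the two orders only through the next two lemmas.

**Lemma 2.2.** *Let the rows of an ordered instance be divided into consecutive groups $A_1,\dots,A_K$. There are pairwise disjoint tame sets $X_1,\dots,X_K\subseteq I\times\mathbb R$ such that $X_k$ contains the base of every row in $A_k$.*

*Proof.* For a row $a$ over the interval $J$, let $\Lambda(a)$ consist of the points $(x,y)\in I\times\mathbb R$ such that either $x$ is to the left of $J$, or the base of $a$ contains a point $(x,y')$ with $y'\ge y$. This set is tame. It contains the bases of $a$ and of all earlier rows, and it misses the bases of all later rows. Moreover, the sets $\Lambda(a)$ increase along the order.

For a nonempty group $A_k$, let $a$ be its last row and let $a'$ be the row preceding its first row. Put $X_k=\Lambda(a)\setminus\Lambda(a')$, subtracting nothing if $a'$ does not exist. For an empty group put $X_k=\emptyset$. ∎

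We call $X_1,\dots,X_K$ the *strips* of the groups.

**Lemma 2.3.** *If a connected set $Y\subseteq I\times\mathbb R$ meets the bases of two columns, then it meets the spine of every column strictly between them.*

*Proof.* Let $y=\phi(x)$ be such a spine. The continuous function $y-\phi(x)$ is negative on the base of the earlier column and positive on the base of the later one. It therefore vanishes somewhere on $Y$. ∎

## 3 The pruning step

Fix an integer $K\ge2$ and a constant $\delta>0$. We are given an ordered instance with $m$ columns and a set $A$ of rows, divided into $K$ consecutive groups with strips $X_1,\dots,X_K$. We may assume that there is at least one row and one column. A small constant $\eta$, depending on $K$ and $\delta$, will be chosen at the end of the section.

### Enclosing the columns

Select a net $A_0\subseteq A$ by F3, and examine every pair formed by a row of $A_0$ and a column. Using the value of $U$ at this moment, define the *shadow* of a set $G\subseteq\mathbb R^2\times\mathbb R$ by
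$$\operatorname{sh}(G)=\{(u,z):\ z-z'\notin U\text{ for some }(u,z')\in G\}.$$
Since $U$ is closed upwards, a shadow is closed downwards in $z$. A pair $(a,b)$ is critical at this moment exactly when $a$ meets $\operatorname{sh}(b)$.

All columns belong to one tame family $\{G_w:w\in\mathbb R^d\}$. Here $w$ records the coefficients of the defining polynomials and which of the finitely many possible formulas combines them. For each $a\in A_0$, the set
$$V_a=\{w: a\cap\operatorname{sh}(G_w)\ne\emptyset\}$$
is tame. Apply F2 to these sets. For each cell $C$ that contains the parameter of a column, form the *solid*
$$D=\bigcup_{w\in C}\operatorname{sh}(G_w).$$
Let $\mathcal D$ be the collection of solids, and let $D_b$ be the solid obtained from the cell of column $b$. They have the following properties.

**S1.** There are $\eta^{-O(1)}$ solids. Each is tame and closed downwards.

**S2.** If $(a,b)$ is critical, now or later, then $a\cap D_b$ contains a point $(u,z)$ with $u$ in the base of $b$.

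**S3.** Each solid meets at most $\eta|A|$ rows.

Property S1 follows from F1 and F2. In particular, the complexity bound for solids does not depend on $A_0$, and this is the bound with which we invoke F3. Property S2 holds because $\operatorname{sh}(b)\subseteq D_b$.

For S3, note that no row of $A_0$ belongs to a critical pair. A cell containing the parameter of a column is therefore disjoint from every $V_a$. Its solid misses all rows of $A_0$, so F3 applies.

### Envelopes along a spine

For a solid $D$ and $u\in\mathbb R^2$, write $D(u)=\{z:(u,z)\in D\}$. For fixed $u$, these sets are closed downwards and hence totally ordered by inclusion. We call the resulting order on $\mathcal D$, with ties allowed, the *ranking* at $u$.

Let $\gamma$ be the spine of a column and let $\mathcal S\subseteq\mathcal D$. A solid $D$ is *exposed* in the strip $X_k$ if there is a point $u\in\gamma\cap X_k$ such that $D(u)\supsetneq S(u)$ for every $S\in\mathcal S$. Enlarging $\mathcal S$ creates no new exposure.

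**Lemma 3.1.** *There is an integer $\beta=O(\log K)$, independent of $\eta$, with the following property. For every spine $\gamma$, there is a set $\mathcal S$ of at most $K(1+\log_2|\mathcal D|)$ solids for which each solid of $\mathcal D$ is exposed in at most $\beta$ strips.*

*Proof.* Consider any solids $D_0,\dots,D_K$, not necessarily distinct. Say that the index $i$ *wins* at $u$ if $D_i(u)\supsetneq D_j(u)$ for all $j\ne i$. List the winning indices in their order along $\gamma$, merging adjacent repetitions.

For any $i$ and $j$, the set of points $u\in\gamma$ with $D_i(u)\supsetneq D_j(u)$ is tame. Hence the list has no alternation longer than a constant that is independent of $K$ and $\eta$. By F4, its length is $O(K\log K)$.

The strips are tame and disjoint, so they cut $\gamma$ into $O(K)$ arcs and points, each meeting at most one strip. The number of indices that win on such an arc is at most one plus the number of changes of winner within it. Consequently, there are $O(K\log K)$ pairs $(i,k)$ such that $i$ wins somewhere on $\gamma\cap X_k$.

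Now let $\mathcal R\subseteq\mathcal D$ be nonempty, and draw $D_0,\dots,D_K$ independently and uniformly from $\mathcal R$. By symmetry, the expected number of strips in which the index $0$ wins is $O(\log K)$. Choose $\beta\geq1$ to be at least twice this bound. By Markov's inequality, $0$ wins in at most $\beta$ strips with probability at least $1/2$. Thus, for some choice of $D_1,\dots,D_K$, at least half of the solids of $\mathcal R$ are exposed in at most $\beta$ strips with respect to $\{D_1,\dots,D_K\}$.

Start with $\mathcal R=\mathcal D$ and $\mathcal S=\emptyset$. Add such a choice of $K$ solids to $\mathcal S$, remove from $\mathcal R$ the solids that are now exposed in at most $\beta$ strips, and repeat. After at most $1+\log_2|\mathcal D|$ repetitions, $\mathcal R$ is empty. ∎

Since $|\mathcal D|$ is constant, exhaustive search finds $\mathcal S$ in constant time.

### Runs of columns

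The *signature* of a planar set $Y$ is the set of pairs $(k,\sigma)$ such that $\sigma$ is the ranking at some point of $Y\cap X_k$. A *run* is a set of consecutive columns. A run is *uniform* if the bases and spines of all its columns have one and the same signature.

**Lemma 3.2.** *In $O(m)$ time, we can partition the columns into at most $W$ runs, each of which is uniform or consists of a single column. The number $W$ depends on $K$ and $\eta$, but not on $m$ or $|A|$.*

*Proof.* For each $k$ and each ranking $\sigma$, consider the set of points of $X_k$ with ranking $\sigma$. By F1, the total number of connected components of these sets is bounded by some $Z=Z(K,\eta)$.

For each component, find the first and the last column whose base it meets, if there are any. Make each of these columns a run by itself. The remaining columns form at most $2Z+1$ runs.

Take one of the latter runs and any component. Either the run lies strictly between the first and last column of the component, or the component misses every base in the run. In the first case, Lemma 2.3 shows that the component meets every spine in the run, and hence every base. Thus the run is uniform.

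We may take $W=4Z+1$. Each column is tested against a constant number of components, which gives the time bound. ∎

We can now state the pruning step.

**Theorem 3.3.** *For every $K\ge2$ and $\delta>0$ there is a constant $W$ such that the following holds. Given an ordered instance with $m$ columns and a set $A$ of rows divided into $K$ consecutive groups, we can examine some pairs and compute, in $O(|A|+m)$ total time,*

1. *for each column, at most $\beta$ groups, said to be **chosen** by it;*
2. *a partition of the columns into at most $W$ runs;*
3. *for each run, at most $\delta|A|$ rows, called its **suspects**.*

*For every pair $(a,b)$ that is still critical, either $b$ chooses the group of $a$, or $a$ is a suspect of the run of $b$. Here $\beta=O(\log K)$ does not depend on $\delta$.*

*Proof.* Construct the solids and the runs. If a run has a single column, examine that column with every row. It then belongs to no critical pair, and needs no chosen groups or suspects.

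For each other run, apply Lemma 3.1 to one of its spines $\gamma$ and obtain $\mathcal S$. A column $b$ of the run chooses the groups in whose strips $D_b$ is exposed. The suspects of the run are the rows that meet a solid of $\mathcal S$. By S1 and S3, their number is at most
$$K(1+\log_2|\mathcal D|)\,\eta|A|=O\big(K\eta\log(1/\eta)\big)\,|A|.$$
We fix $\eta$ so that this is at most $\delta|A|$. This also fixes $W$. Every step takes $O(|A|+m)$ time.

Let $(a,b)$ be critical, with $b$ in this run and $a$ in a group $A_k$ that $b$ does not choose. By S2, there is a point $(u,z)\in a\cap D_b$ with $u$ in the base of $b$. By Lemma 2.2, $u\in X_k$. Since the run is uniform, some point $u'\in\gamma\cap X_k$ has the same ranking as $u$.

As $D_b$ is not exposed in $X_k$, we have $D_b(u')\subseteq S(u')$ for some $S\in\mathcal S$. The rankings agree, so $D_b(u)\subseteq S(u)$ as well. Hence $(u,z)\in a\cap S$, and $a$ is a suspect. ∎

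## 4 Detecting intersections between terrains

We now solve an ordered instance with at most $n$ rows and at most $n$ columns in $O(n^{1+\varepsilon})$ time.

### Preliminaries of the algorithm

Assume that $0<\varepsilon\le1$, and put $\tau=\varepsilon/4$ and $\delta=\tau/2$. We choose the remaining constants in the following order.

1. Choose $K$ so large that $2\beta\le K^\tau$.
2. Let $W$ be given by Theorem 3.3 for $K$ and $\delta$.
3. Choose an integer $L\ge4$ with $L^\varepsilon\ge16(W+2)$.
4. Choose an integer $N$ so large that $M=K^N$ satisfies $M^\tau\ge L\,2^L$.

It is essential that $W$ depends on neither $L$ nor $N$.

Divide the columns into $L$ consecutive *blocks*, each with at most $\lceil n/L\rceil$ columns. Distribute the rows, in order, among the $M$ leaves of a complete $K$-ary tree of depth $N$, with at most $\lceil n/M\rceil$ rows per leaf. Blocks and leaves may be empty. Each row has $N$ *ancestors*, namely the internal nodes on the path to its leaf.

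Each row $a$ keeps a set $B(a)$ of blocks, and each column $b$ keeps a set $E(b)$ of leaves. The *covering invariant* states that, for every critical pair $(a,b)$ of the instance, the block of $b$ belongs to $B(a)$ or the leaf of $a$ belongs to $E(b)$.

Initially, every $B(a)$ contains all blocks and every $E(b)$ is empty, so the invariant holds. The algorithm shrinks the sets $B(a)$ while keeping the sets $E(b)$ small.

### The algorithm

We perform $\lceil\log_2L\rceil$ rounds, each consisting of three steps.

**Pruning.** For every set $B$ of blocks and every internal node $v$, let $A_{B,v}$ be the set of rows $a$ under $v$ with $B(a)=B$ at the start of the round. The children of $v$ divide $A_{B,v}$ into $K$ consecutive groups. Apply Theorem 3.3 to these rows and to all the columns. We refer to this application as the *call* $(B,v)$. In it, each column chooses at most $\beta$ children of $v$. If $A_{B,v}$ is empty, none are chosen.

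**Updating the columns.** Fix a column $b$ and a set $B$ of blocks. A path from the root to a leaf *deviates* at an internal node $v$ if it continues to a child that $b$ did not choose in the call $(B,v)$. Add to $E(b)$ every leaf whose path deviates at fewer than $\tau N$ nodes. Do this for every $b$ and every $B$.

**Updating the rows.** Fix a row $a$ and let $B=B(a)$. An ancestor $v$ of $a$ *votes* for a block of $B$ if, in the call $(B,v)$, the row $a$ is a suspect of some run that meets this block. Keep in $B(a)$ only the blocks that receive at least $\tau N$ votes.

After the last round, we recursively solve two families of ordered instances:

- for each leaf, its rows together with the columns $b$ for which $E(b)$ contains that leaf;
- for each block, its columns together with the rows $a$ for which $B(a)$ contains that block.

Before recursing, we cut the column set of each instance in the first family into as few parts as possible of size at most $\lceil n/M\rceil$. Likewise, we cut the row set of each instance in the second family into parts of size at most $\lceil n/L\rceil$. Each part gives one recursive call. When $n\le M$, we simply examine all pairs.

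### Analysis of the algorithm

**Lemma 4.1.** *Each round preserves the covering invariant.*

*Proof.* Let $(a,b)$ be critical at the end of the round. Then it was critical throughout the round. If the leaf of $a$ was already in $E(b)$, there is nothing to prove. Otherwise, the block of $b$ belonged to $B=B(a)$ at the start of the round.

Consider the path to the leaf of $a$, and its deviations for $b$ and $B$. If there are fewer than $\tau N$ deviations, then this leaf is added to $E(b)$.

Suppose there are at least $\tau N$. At each node $v$ where the path deviates, Theorem 3.3 shows that $a$ is a suspect of the run of $b$ in the call $(B,v)$. Thus $v$ votes for the block of $b$. This block receives at least $\tau N$ votes and stays in $B(a)$. ∎

**Lemma 4.2.** *After the last round, $|E(b)|\le M^{3\tau}$ for every column $b$.*

*Proof.* Fix a round, a column $b$ and a set $B$. There are at most $2^N$ possibilities for the set of levels at which a path deviates. Given this set, the path has at most $K$ continuations at each of these levels and at most $\beta$ at every other level. The number of leaves added is therefore at most
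$$2^N K^{\tau N}\beta^N\le K^{2\tau N}=M^{2\tau}.$$
There are at most $L$ rounds and $2^L$ sets $B$, and $L2^L\le M^\tau$. ∎

**Lemma 4.3.** *After the last round, $\sum_a|B(a)|\le(W+1)n$.*

*Proof.* Let $\Phi$ and $\Phi'$ be the values of this sum before and after a round.

In a call $(B,v)$, both the blocks and the runs partition the columns into intervals. Hence at most $|B|+W$ pairs consist of a block of $B$ and a run that meets it. Each run has at most $\delta|A_{B,v}|$ suspects. Counted over all rows, the call therefore produces at most $\delta(|B|+W)|A_{B,v}|$ votes.

Each row takes part in exactly $N$ calls. The total number of votes in the round is thus at most $\delta N(\Phi+Wn)$. Every block that stays in a set $B(a)$ needs at least $\tau N$ votes, so
$$\Phi'\le\frac{\delta}{\tau}(\Phi+Wn)=\frac{\Phi+Wn}{2}.$$
Initially $\Phi\le Ln$. After $t$ rounds, $\Phi\le Wn+Ln/2^t$, and the claim follows with $t=\lceil\log_2L\rceil$. ∎

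By Lemma 4.1, every pair that is still critical occurs in a recursive call. By induction, no critical pair of the instance remains when these calls return. This proves correctness.

The rounds make a constant number of calls to Theorem 3.3 and take $O(n)$ time in total. By Lemma 4.2, the first family produces at most $M^{1+3\tau}+M$ recursive calls of size $\lceil n/M\rceil$. By Lemma 4.3, the second produces at most $(W+1)L+L$ calls of size $\lceil n/L\rceil$. The running time therefore satisfies
$$R(n)\le 2M^{1+3\tau}R(\lceil n/M\rceil)+(W+2)L\,R(\lceil n/L\rceil)+O(n).$$

For $n>M\ge L$, the ceilings at most double their arguments. Suppose that $R(n')\le c\,(n')^{1+\varepsilon}$ for all $n'<n$. Since $2^{1+\varepsilon}\le4$ and $M^\tau\ge L2^L\ge64$, we get
$$R(n)\le c\,n^{1+\varepsilon}\Big(8M^{-\tau}+4(W+2)L^{-\varepsilon}\Big)+O(n)\le\frac c2\,n^{1+\varepsilon}+O(n).$$
For a sufficiently large $c$, induction gives $R(n)\le c\,n^{1+\varepsilon}$. Applying this to the instances of Lemma 2.1, with a smaller $\varepsilon$ to absorb the logarithms, proves our main result.

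**Theorem 4.4.** *Let $f$ and $g$ be terrains of total size $n$. For any fixed $\varepsilon>0$, the infimum of $f-g$ on their common domain can be computed in $O(n^{1+\varepsilon})$ deterministic time. Within the same time, we find a point attaining it or determine that there is none.*

A *polyhedral terrain* is the graph of a continuous piecewise linear function. Its faces can be split into linearly many relatively open pieces of constant complexity, so it is a terrain in our sense. Two such graphs over a connected common domain intersect exactly when $f-g$ takes both a nonpositive and a nonnegative value. We decide this by applying Theorem 4.4 to $(f,g)$ and to $(g,f)$.

**Corollary 4.5.** *Given two polyhedral terrains of total complexity $n$ over a connected common domain, we can decide whether they intersect, and compute their smallest and largest vertical distances, in $O(n^{1+\varepsilon})$ time.*

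## 5 Penetration depth and related problems

### Convex polyhedra in 3D space

Let $P$ and $Q$ be bounded convex polyhedra with nonempty interiors, and let $h_P(v)=\max_{p\in P}\langle p,v\rangle$. The interiors of $P$ and $Q+t$ are disjoint exactly when a plane separates them. This happens exactly when
$$\langle t,v\rangle\ge h_P(v)+h_Q(-v)$$
for some $v\ne0$. The penetration depth is therefore $\max(0,\rho)$, where
$$\rho=\min_{v\ne0}\frac{h_P(v)+h_Q(-v)}{\|v\|}.$$
If $\rho>0$ and $v$ attains the minimum, then $\rho v/\|v\|$ is a shortest separating translation. For $Q=P$, the number $\rho$ is the width of $P$.

It suffices to let $v$ range over the six square faces of the cube $[-1,1]^3$. On one such square, put
$$f(v)=\frac{h_P(v)}{\|v\|},\qquad g(v)=-\frac{h_Q(-v)}{\|v\|}.$$
The normal fan of $P$ induces a convex subdivision of the square of size $O(n)$. Triangulate it. On each vertex, open edge and open triangle, we have $f(v)=\langle p,v\rangle/\|v\|$ for a fixed vertex $p$ of $P$. Hence $f$ is a terrain of size $O(n)$, and so is $g$.

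These terrains can be constructed in $O(n\log n)$ time, including a convex hull computation if the input is a point set. Six applications of Theorem 4.4 give $\rho$.

**Theorem 5.1.** *The penetration depth of two convex polyhedra in $\mathbb R^3$ of total complexity $n$, together with a shortest separating translation, can be computed in $O(n^{1+\varepsilon})$ deterministic time. So can the width of a set of $n$ points in $\mathbb R^3$.*

### The thinnest annulus

Let $S$ be a set of $n$ points in the plane. The thinnest annulus with center $u$ that contains $S$ has width $f(u)-g(u)$, where
$$f(u)=\max_{p\in S}\|u-p\|,\qquad g(u)=\min_{p\in S}\|u-p\|.$$
Compute the farthest-point and nearest-point Voronoi diagrams of $S$, and their trapezoidal decompositions, in $O(n\log n)$ time. They present $f$ and $g$ as terrains of size $O(n)$, so Theorem 4.4 applies.

**Theorem 5.2.** *Given $n$ points in the plane, the infimum of the widths of the annuli containing them can be computed in $O(n^{1+\varepsilon})$ deterministic time. If the infimum is attained, a thinnest annulus is found within the same time.*

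### The longest segment in a polygon

Let $P$ be a simple polygon with $n$ vertices, no three of them collinear. We use the reduction of Chazelle and Sharir [13], which is also the starting point of [3, 4].

In $O(n\log n)$ time, find a diagonal $e$ that splits $P$ into polygons $P_1$ and $P_2$, each with at most $2n/3+O(1)$ vertices [7]. Segments contained in $P_1$ or in $P_2$ are handled recursively. Segments through an endpoint of $e$ are handled in $O(n\log n)$ time by an angular sweep about that endpoint. Every other segment in $P$ crosses the relative interior of $e$ transversally.

Take $e$ to be vertical, and represent a line crossing it by its slope and intercept. Let $f_i$ be the length of the longest segment of this line that starts on $e$ and stays in $P_i$. The visibility structure of Chazelle and Guibas [12] partitions these lines, in $O(n\log n)$ time, into a convex subdivision of size $O(n)$ on each cell of which the segment ends on a fixed edge of $P_i$. After a trapezoidal decomposition, $f_i$ is thus a terrain of size $O(n)$.

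Applying Theorem 4.4 to $(-f_1,f_2)$ maximizes $f_1+f_2$. The two recursive calls have $n+2$ vertices in total and are balanced, so the whole recursion takes $O(n^{1+\varepsilon})$ time.

**Theorem 5.3.** *A longest segment contained in a simple polygon with $n$ vertices, no three of them collinear, can be computed in $O(n^{1+\varepsilon})$ deterministic time.*

All these bounds are optimal up to the factor $n^\varepsilon$, since the input must be read. Their constants grow very quickly as $\varepsilon$ decreases, because each round treats all $2^L$ sets of blocks separately. We do not know whether the factor $n^\varepsilon$ can be replaced by a polylogarithmic one.
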